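# The BPS cohomology of compound Du Val singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the BPS cohomology of a noncommutative crepant resolution of a compound Du Val singularity, isolated or not, in every dimension vector. It is nonzero exactly on the restricted roots. At a real restricted root it is the vanishing cohomology of an explicit plane curve singularity of type A, D or E. This turns van Garderen's vanishing theorem into an exact criterion at the level of Hodge structures. It also proves Davison's purity and cohomological strong rationality conjectures for flopping curves.

## 1. Introduction

### 1.1 Setting

Let $R$ be a complete local cDV singularity over $\mathbb C$, and fix $t\in R$ with $R/t$ Du Val. Let $\Lambda$ be a noncommutative crepant resolution (NCCR) of $R$. As in [vG], assume that $\Lambda=\operatorname{Jac}(Q,W)$ is the completed Jacobi algebra of a symmetric quiver with polynomial potential.

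By [IW2], $\Lambda/t\cong e_J\Pi e_J$. Here $\Pi$ is the completed preprojective algebra of an affine Dynkin diagram $\hat\Delta$, $J\subset\hat\Delta$, and $e_J=\sum_{v\notin J}e_v$. Thus $Q_0=\hat\Delta\setminus J$. Let $\pi:\mathbb Z\hat\Delta\to\mathbb ZQ_0$ be the projection. The set $\mathrm{RR}$ of *restricted roots* consists of the nonzero images of roots. Let $r$ be the image of the minimal imaginary root. A restricted root is *real* if it is not a multiple of $r$.

On the coarse moduli space of $\delta$-dimensional representations of $Q$, Davison and Meinhardt [DM] define the BPS sheaf $\phi_{\operatorname{tr}W}\mathrm{IC}$. It is taken to be zero if there are no simple representations. Write $B(\delta)$ for its stalk at the origin, a graded monodromic mixed Hodge structure. Its class is the Hodge realisation of the motivic invariant $\Omega(\delta)$ of [vG], and its Euler characteristic is $\Omega^{\rm num}(\delta)$.

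For a function germ $g$ on $(\mathbb C^d,0)$, put $V(g)=\mathbb L^{-d/2}\otimes(\phi_g\mathbb Q)_0$. This is unchanged by adding squares of new variables, and $V(x^2)=\mathbb Q$.

### 1.2 Previous results

* Van Garderen [vG] proved that $\Omega(\delta)=0$ if $\delta/\gcd(\delta)\notin\mathrm{RR}$. This leaves every multiple of a restricted root undecided. His symmetries are numerical ones for indivisible classes, and motivic ones under a rigidification hypothesis.
* For an irreducible flopping curve $C$, Davison [D1] proved that the $k$th BPS cohomology of the contraction algebra lies in degree zero and has dimension the Gopakumar–Vafa (GV) invariant $n_k$. He conjectured that it is **pure**, and that the BPS cohomology of sheaves of class $k[C]$ is **independent of the Euler characteristic** [D1, §§1.3–1.4]. Purity is still listed as a conjecture in [D2, Conjecture 3.6].
* Refined invariants have been computed in examples, including flops of length one [DM2], a family of flops of length two [vG2], and dihedral quotients [MR].
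* For flops the numerical theory is complete. See [BKL, NW] for the role of roots and [Ko, Appendix C] for numerical $\chi$-independence. Brown–Wemyss [BW] and Karmazyn–Pan [KP] list the GV invariants that occur.
* Cohomological $\chi$-independence is known in other geometries, notably Higgs bundles [KK] and products of a symplectic surface with a line [DHKSV].

### 1.3 New results

After a base change $t=s^N$, the algebra $\Lambda$ becomes a corner $e_J\Pi^\lambda e_J$ of a deformed preprojective algebra, for a linear map $\lambda:\mathbb Z\hat\Delta\to s\mathbb C[[s]]$ (Proposition 5.1). For a real restricted root $\delta$, set
$$\ell(\delta)=\max\{m: m\delta\in\mathrm{RR}\},\qquad n(\delta)=\sum_{\alpha\text{ a root},\ \pi(\alpha)=\delta}\operatorname{ord}_t\lambda(\alpha)\ \in\mathbb N\cup\{\infty\}.$$
Let $g(\ell,n)$ be the plane curve singularity of type
$$A_n\ \text{ if }\ell=1,\qquad D_n\ \text{ if }\ell=2,\qquad E_n\ \text{ if }\ell\ge3.$$
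We allow $A_\infty=y^2$ and $D_\infty=xy^2$, for which $V=\mathbb L^{-1/2}$ and $V=\mathbb Q$ respectively. It is part of the theorem that $n(\delta)$ lies in the required range.

**Theorem A.** *Let $0\ne\delta\in\mathbb NQ_0$.*

1. *If $\delta\notin\mathrm{RR}$, then $B(\delta)=0$.*
2. *If $\delta$ is a real restricted root, then $B(\delta)\cong V\big(g(\ell(\delta),n(\delta))\big)$.*
3. *If $\delta$ is a multiple of $r$, then $B(\delta)\cong\mathbb L^{-3/2}\oplus(\mathbb L^{-1/2})^{\oplus(|Q_0|-1)}$.*

Part (3) follows from the known case of $\mathbb C^3$. The substance is in (1) and (2), which rest on the next theorem.

Call a crepant resolution $Y\to\operatorname{Spec}R$ *irreducible* if its reduced closed fibre is one curve $C$. Its standard NCCR $\Lambda_Y$ has two vertices $0$ and $*$, and its contraction algebra is $A=\Lambda_Y/(e_0)$. Its length is $\ell=\ell([C])$, and we put $n_k=n(k[C])$. For flops, the $n_k$ are the GV invariants [BKL, KP]. For a one-vertex quiver we write $B_k(W)$ for $B(k)$.

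**Theorem B.** *Let $W$ be any polynomial potential with $\operatorname{Jac}(W)\cong A$. If $\dim A<\infty$, it may instead be any convergent potential. Then $B_k(W)=0$ for $k>\ell$, and $B_k(W)\cong V\big(g(\lfloor\ell/k\rfloor,n_k)\big)$ for $k\le\ell$. The singularities are as follows.*

| $\ell$ | singularities for $k=1,\dots,\ell$ |
|---|---|
| 1 | $A_{n_1}$ |
| 2 | $D_{n_1},\ A_{n_2}$ |
| 3 | $E_6,A_3,A_1$, or $E_7,A_{n_2},A_1$ with $4\le n_2\le\infty$ |
| 4 | $E_6,D_5,A_2,A_1$ |
| 5 | $E_8,D_6,A_4,A_2,A_1$ |
| 6 | $E_6,E_6,D_4,A_3,A_2,A_1$ |

**Corollary C.**

1. *The motivic invariant $\Omega(\delta)$ is nonzero for every positive restricted root. Its Hodge and numerical realisations vanish if and only if $\delta\notin\mathrm{RR}$.*
2. *For real $\delta$, the number $\Omega^{\rm num}(\delta)$ is $n(\delta)$ if this is finite, $-1$ in type $A_\infty$, and $+1$ in type $D_\infty$.*
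3. *$B(\delta)$ is pure, depends only on $\pm\delta$ modulo $r$, and is preserved by mutation.*
4. *Davison's two conjectures hold for flopping curves of every length.*

The new vanishing and symmetry statements concern Hodge structures. I do not prove that they lift to the Grothendieck ring of varieties.

The proof writes each contraction algebra as the Jacobi algebra of a sum of one-variable functions of matrices. The BPS cohomology is then computed through a symmetric group action on a family of quiver varieties. This use of Weyl group actions is inspired by [CBV, HLV].

## 2. Generalities on BPS sheaves

We use three standard facts.

**(I)** The BPS sheaf, twisted by $\mathbb L^{1/2}$, is the first perverse cohomology of the direct image of the vanishing cycle complex on the stack of representations [DM].

**(II)** Let $\theta$ be a King stability condition with $\theta(\delta)=0$. The BPS sheaf is the direct image of the analogous sheaf $\mathcal{BPS}^\theta$ on the $\theta$-semistable moduli space ([DM], [T1, §4]). So $B(\delta)$ is the cohomology of $\mathcal{BPS}^\theta$ on the locus of semistable $\Lambda$-modules.

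**(III)** For a closed embedding $i$, adjunction gives a morphism $i^*\phi\to\phi\, i^*$ of complexes of monodromic mixed Hodge modules. Whether it is an isomorphism can be checked on the underlying sheaves.

We write $W\sim W'$ for formal right equivalence of potentials.

**Lemma 2.1.** *The germ of the BPS sheaf at the origin is unchanged by formal right equivalence between polynomial or convergent potentials. It is also unchanged by adding a nondegenerate quadratic potential in new arrows.*

*Proof.* A formal right equivalence induces a formal automorphism of the coarse moduli space taking one trace function to the other. By Artin approximation there is also an isomorphism of étale or analytic germs doing so. For the second claim, Thom–Sebastiani shows that the complex on the stack is unchanged. No orientation character occurs, because the gauge group is connected. Now use (I). ∎

**Lemma 2.2.** *Give the arrows positive weights, and let $W$ have lowest weight part $W_0$. Suppose that a set of cycles spans $HH_0(\operatorname{Jac}W_0)$ in all weights above that of $W_0$. Then $W\sim W_0+(\text{a series in these cycles of higher weight})$.*

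*Proof.* A substitution $a\mapsto a-\eta_a$ removes a homogeneous term $\sum\eta_a\partial_aW_0$, and otherwise changes only terms of higher weight. Induct on the weight. ∎

In particular the quadratic part of a potential splits off, leaving a *reduced* potential of order at least three.

**Lemma 2.3.** *Let $M_a$ be distinct $\theta$-stable representations satisfying the Jacobi relations of a polynomial potential $W$, with $\operatorname{tr}W(M_a)=0$. There is a symmetric quiver with polynomial potential $(Q',W')$ such that:*

* *the germ of $\mathcal{BPS}^\theta$ at $M=\bigoplus M_a^{k_a}$ is the germ at the origin of the BPS sheaf of $W'$ in dimension $(k_a)$;*
* *finite-dimensional $\operatorname{Jac}(W')$-modules are equivalent to iterated extensions of the $M_a$ satisfying the Jacobi relations.*

*Proof.* Take as arrows of $Q'$ cocycles representing bases of the spaces $\operatorname{Ext}^1_{\mathbb CQ}(M_a,M_b)$. The map $v\mapsto M+v$ is a Luna slice [AL]. The function $\operatorname{tr}W(M+v)$ is the trace of a polynomial potential $W'$ independent of the $k_a$. This proves the first claim.

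Path algebras are hereditary, so the exact functor $v\mapsto M+v$ identifies nilpotent representations of $Q'$ with iterated extensions of the $M_a$ over $\mathbb CQ$. The action map from the gauge group times the slice is smooth at $0$, hence at every nilpotent $v$. So such a $v$ is critical exactly when $M+v$ is. ∎

Isomorphic Jacobi algebras need not have right equivalent potentials. The following $\mu$-constant argument deals with this.

**Lemma 2.4.** *Let $W_0,W_1$ be convergent potentials in $d\geq2$ variables with the same Jacobian ideal $I$, of finite codimension. If $B_k(W_1)$ is zero, or is $V(g)$ for an isolated ADE singularity $g$, then $B_k(W_0)\cong B_k(W_1)$.*

*Proof.* Put $f_u=\operatorname{tr}((1-u)W_0+uW_1)$, a function near the origin of $\mathfrak{gl}_k^d$ and of its quotient $X$. The Jacobian ideals of $f_0$ and $f_1$ at $0$ agree, since after completion both are generated by the matrix entries of elements of $I$. Call this ideal $\mathfrak j$. For $u$ in a cofinite set $U\ni0,1$, the partial derivatives of $f_u$ span $\mathfrak j/\mathfrak{mj}$. By Nakayama's lemma, the relative critical locus near $0\times U$ is cut out by $\mathfrak j$. It therefore consists of nilpotent representations.

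The noncommutative Hilbert scheme is smooth over the stack of representations and projective over $X$. Up to shift, $\mathrm{IC}_X$ is a summand of the direct image of its constant sheaf. Embed $X$ in an affine space. It follows that $df_u(x)$ lies in the singular support of $\mathrm{IC}_X$ only if there is a critical representation above $x$. Near $0\times U$ this forces $x=0$.

Fix $u_0\in U$ and a closed Milnor ball $D$ for $f_{u_0}$. Its boundary is transverse to the strata of $f_{u_0}^{-1}(0)$. So at boundary points where $f_{u_0}=0$, no nonzero multiple of $df_{u_0}$ lies in the singular support of $\mathrm{IC}_X|_D$. By compactness this persists for $(f_u,u)$ near $(0,u_0)$. At $x=0$ we have $f_u=\partial_uf_u=0$.

Hence, near $(0,u_0)$, the singular support of the direct image of $\mathrm{IC}_X|_D\boxtimes\mathbb Q_U$ under $(f_u,u)$ has zero $du$-component. That direct image is therefore constant in $u$ [KS, 5.4.4–5.4.5]. So $\phi_f(\mathrm{IC}_X\boxtimes\mathbb Q_U)$ is locally constant along $0\times U$, and the maps (III) identify its stalks with the $B_k(W_u)$.

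Thus the Hodge numbers of $B_k(W_u)$ and the conjugacy class of its monodromy are constant on the connected set $U$. The same holds after twisting by $\mathbb L^{3/2}$. Now $V(g)\otimes\mathbb L^{3/2}$ is the vanishing cohomology of a Du Val surface singularity. It has Hodge type $(1,1)$, and its monodromy has finite order and no eigenvalue $1$. Such a structure is determined by its monodromy. ∎

## 3. Model potentials

For $2\le\ell\le6$, define square matrices $X_i$ over $\mathbb C\langle x,y\rangle$, of sizes $m_i$, and integers $p_i$.

* For $\ell=2,3,4,6$, take $(X_1,X_2,X_3)=(x,y,-x-y)$, with $p=(2,2,2)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$ respectively.
* For $\ell=5$, take $X_1=\begin{pmatrix}y&1\\x&0\end{pmatrix}$ and $X_2=-y$, with $p=(5,4)$.

In all cases $\sum m_i=3$ and $\sum\operatorname{tr}X_i=0$. A *model potential of length $\ell$* is
$$W_F=\sum_i\operatorname{tr}F_i(X_i),\qquad F_i\in\mathbb C[[z]]\text{ of order exactly }p_i+1.$$

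**Lemma 3.1.** *Let $x,y$ lie in any ring, and let $T_i$ be matrices over it commuting with $X_i$. The coefficients of $dx$ and $dy$ in $\sum\operatorname{tr}(T_i\,dX_i)$ vanish if and only if $T_i=T\cdot1_{m_i}$ for a single element $T$ commuting with $x$ and $y$.*

*Proof.* For $\ell\ne5$ the condition is $T_1=T_2=T_3$. For $\ell=5$, write $T_1=\begin{pmatrix}a&b\\c&d\end{pmatrix}$. The condition is $b=0$ and $a=T_2$. Then $T_1X_1=X_1T_1$ gives $c=0$, $d=a$ and $[a,x]=[a,y]=0$. ∎

So the Jacobi relations of $W_F$ say exactly that
$$F_i'(X_i)=t\cdot1_{m_i}\quad\text{for one central element }t.\tag{3.1}$$

**Roots.** Let $L$ be the lattice of $\mu=(\mu_{ij})\in\bigoplus_i\mathbb Z^{p_i}$ such that $\sum_j\mu_{ij}=m_ik$ for one integer $k$, the *degree* of $\mu$. Put $(\mu,\mu)=\sum\mu_{ij}^2-k^2$. The vectors
$$\epsilon_{i,j+1}-\epsilon_{ij},\qquad \alpha_*=\sum_i\sum_{j\le m_i}\epsilon_{ij}$$
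form a basis. Its Gram matrix is the Cartan matrix of $\Gamma_\ell=D_4,E_6,E_7,E_8,E_8$ for $\ell=2,\dots,6$. The vertex $*$ is the unique one with coefficient $\ell$ in the highest root.

Thus roots of degree $k\ge1$ exist exactly for $k\le\ell$. Roots have minimal norm, so for such $k$ they are precisely the *balanced* vectors of degree $k$: those with $|\mu_{ij}-\mu_{ij'}|\le1$ for all $i,j,j'$.

The next lemma is a version of Karmazyn's presentations [Kar], written so that length five has the same form as the others.

**Lemma 3.2.** *Let $\lambda_{ij}$ lie in a commutative $\mathbb C$-algebra $K$. Put $\lambda(\mu)=\sum\lambda_{ij}\mu_{ij}$ and $P_i(z)=\prod_j(z-\lambda_{ij})$. Then*
$$e_*\Pi^\lambda(\Gamma_\ell)e_*\cong K\langle x,y\rangle/(\text{entries of the }P_i(X_i)).$$

*Proof.* Root the tree at $*$. Let $a_v$ be the arrow from $v$ to its parent, and $b_v$ the opposite arrow. Write the relation at $v$ as $b_va_v-\sum_ua_ub_u=\lambda(\alpha_v)$, summing over the children $u$ of $v$. The first term is absent at $*$.

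Consider a leg with vertices $1,\dots,p-1$ and parameters $\lambda_{j+1}-\lambda_j$. Paths down the leg and back are polynomials in $z=a_1b_1+\lambda_1$, and $\prod_j(z-\lambda_j)=0$. The leg imposes no further relation. Indeed, a module $E$ on which this equation holds extends along the leg by $E_j=(z-\lambda_1)\cdots(z-\lambda_j)E$, with $a_j$ the inclusion and $b_j=z-\lambda_j$. Eliminating the three legs proves the lemma for $\ell\neq5$.

For $\ell=5$, eliminating the legs leaves $*$ and the trivalent vertex, joined by arrows $a,b$. At the trivalent vertex there are loops $u$ and $z=u+ba$, with relations $q(u)=0$ and $q'(z)=0$. Here
$$q(z)=(z-\lambda_{11})(z-\lambda_{12})=z^2+cz+d,\qquad qq'=P_1.$$
First impose only $q(u)=0$. The corner at $*$ is then free on $y=ab-c$ and $x=a(u+c)b-d$. Over this corner, paths from $*$ to the other vertex have basis $(zb,b)$, and paths back have basis $(a,a(u+c))$. We have
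$$q(z)=zb\cdot a+b\cdot a(u+c).$$
It follows that $z$ acts on $(zb,b)$ by the matrix $X_1$. It also follows that the four elements $\{a,a(u+c)\}\,q'(z)\,\{zb,b\}$ are the entries of $P_1(X_1)$. These four generate the relations that $q'(z)=0$ imposes on the corner. The remaining leg, at $*$, imposes $P_2(-y)=0$. ∎

We also need a result of [CBH, §7].

**(S)** For a Dynkin diagram over an algebraically closed field of characteristic zero, the dimension vectors of the simple $\Pi^\lambda$-modules are the simple roots of the root system $\{\alpha:\lambda(\alpha)=0\}$.

Given $F$, let $P_i\in\mathbb C[[t]][z]$ be the Weierstrass polynomial of $F_i'(z)-t$. Its roots $\lambda_{ij}$ lie in $O=\mathbb C[[s]]$, where $t=s^N$. The algebra $\Pi^\lambda(\Gamma_\ell)$ is finite over $O$, hence complete. So (3.1) and Lemma 3.2 give
$$\operatorname{Jac}(W_F)\otimes_{\mathbb C[[t]]}O\cong e_*\Pi^\lambda(\Gamma_\ell)e_*.\tag{3.2}$$
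Put $n_k(F)=\sum\operatorname{ord}_t\lambda(\alpha)$, summing over roots of degree $k$. By (S), $\operatorname{Jac}(W_F)$ is infinite-dimensional exactly when some $n_k(F)$ is infinite.

## 4. The BPS cohomology of a model potential

Fix $k\geq1$. Let
$$\mathfrak t=\Big\{\xi\in\prod_i\mathbb C^{m_ik}:\sum\xi_{ij}=0\Big\},\qquad S=\prod_iS_{m_ik},\qquad h(\xi)=\sum_{i,j}F_i(\xi_{ij}).$$
Let $\nu^i=(p_i,\dots,p_i,r_i)$ be the partition of $m_ik$ with $0\le r_i<p_i$. Let $S_\nu\subset S$ be the corresponding Young subgroup. Then $h$ descends to a function $h_\nu$ on the smooth variety $\mathfrak t/S_\nu$.

**Proposition 4.1.** *If the $F_i$ are polynomials, then $B_k(W_F)=0$ for $k>\ell$, and $B_k(W_F)\cong V(h_\nu)$ for $k\le\ell$.*

*Proof.* Let $X=\mathfrak{gl}_k^2/\!/GL_k$. The characteristic polynomials of the $X_i$ define a map $c:X\to\mathfrak t/S$. Put $Z=(X\times_{\mathfrak t/S}\mathfrak t)_{\rm red}$, with projection $\varpi:Z\to\mathfrak t$. The function $\operatorname{tr}W_F$ pulls back to $h\varpi$. Every component of $Z$ dominates $X$, because $\mathfrak t\to\mathfrak t/S$ is finite and flat. Moreover $\mathrm{IC}_X$ is the $S$-invariant part of the direct image of $\mathrm{IC}_Z$.

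**Step 1. There is a projective surjection $q:\tilde X\to Z$ with $\varpi q$ smooth.**

Consider pairs $(x,y)$ together with an $X_i$-invariant complete flag in each $\mathbb C^{m_ik}$. Choose integer weights for the graded pieces of the flags. Take them strictly increasing along each flag, with total sum zero, and with no nonempty proper subsum zero. They define an ample linearisation for $PGL_k$.

A semistable flagged pair has no nontrivial idempotent endomorphism. Such an idempotent would give a one-parameter subgroup fixing the point, with weight a nonempty proper subsum. So the endomorphism algebra is local. On a closed semistable orbit its unit group is reductive, so the algebra is $\mathbb C$. By semicontinuity the same holds at every semistable point.

Hence $PGL_k$ acts freely on the semistable locus, and the quotient $\tilde X$ is projective over $X$. The ordered eigenvalues define $q$. All flags over a simple pair are stable, by the Hilbert–Mumford criterion. So $q$ has dense image and is surjective.

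For smoothness, let $\mathfrak n_i$ denote the strictly upper triangular matrices, and consider
$$(x,y,(g_i))\longmapsto(g_i^{-1}X_ig_i)\in\Big\{(Y_i)\in\bigoplus_i\mathfrak{gl}_{m_ik}/\mathfrak n_i:\ \sum\operatorname{tr}Y_i=0\Big\}.$$
A covector killing the image of the differential is a tuple $(T_i)$ that preserves the flags, commutes with $(X_i)$, and satisfies the condition of Lemma 3.1. It is therefore an endomorphism of the flagged pair. At a semistable point it is scalar, hence zero on the target. So the map is a submersion there. Base change to the diagonal matrices $\mathfrak t$ shows that $\varpi q$ is smooth.

**Step 2. A product formula.**

By the decomposition theorem, $\mathrm{IC}_Z$ is a sum of shifted summands of $q_*\mathbb Q$. Applying (III) to the graph of $\varpi$ gives a natural map
$$\mathcal F\otimes\varpi^*\phi_h\mathbb Q\longrightarrow\phi_{h\varpi}\mathcal F.$$
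It is an isomorphism for $\mathcal F=q_*\mathbb Q$, since $q$ is proper and $\varpi q$ is smooth. So it is an isomorphism for $\mathcal F=\mathrm{IC}_Z$, where it is also $S$-equivariant.

Give $y$ and $\xi$ weight one, and give $x$ weight $m_1$. Then $Z$ is a cone, so $H^*(Z,\mathrm{IC}_Z)=(\mathrm{IC}_Z)_0$. I claim that the restriction
$$H^*(Z,\mathrm{IC}_Z)\to H^*(\varpi^{-1}(\xi),\mathrm{IC}_Z)$$
is an isomorphism for every $\xi$. For $\xi=0$ this holds because the fibre is again a cone. Otherwise restrict to the cone $\varpi^{-1}(\mathbb C\xi)$, and let $f$ be the coordinate on $\mathbb C\xi$. By homogeneity, the restriction map is the specialisation map to the stalk at $0$ of the nearby cycles of $f$. The vanishing cycles of $f$ are zero, by Step 1 after base change to $\mathbb C\xi$. This proves the claim.

Put $\mathbb H=H^*(Z,\mathrm{IC}_Z)\otimes\mathbb L^{\dim\mathfrak t/2}$. This representation of $S$ does not depend on $F$. Taking invariants gives
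$$B_k(W_F)\cong(\mathbb H\otimes V(h))^S.\tag{4.1}$$
In the same way, for arbitrary polynomials $F_i$ and any $\xi$ with $h(\xi)=0$,
$$H^*\big(c^{-1}(S\xi),\phi_{\operatorname{tr}W_F}\mathrm{IC}_X\big)\cong(\mathbb H\otimes V(h,\xi))^{S_\xi}.\tag{4.2}$$
Here $V(h,\xi)$ refers to the germ of $h$ at $\xi$, and $S_\xi$ is the stabiliser.

**Step 3. For $\mu\in L$ of degree $k$ with nonnegative entries,**
$$(\mathbb H\otimes\operatorname{sgn})^{S_\mu}\cong\begin{cases}\mathbb Q&\text{if }\mu\text{ is a root},\\0&\text{otherwise.}\end{cases}\tag{4.3}$$

Choose $\lambda_{ij}\in\mathbb C$ so that the kernel of $\lambda$ on $L\otimes\mathbb Q$ is exactly $\mathbb Q\mu$. For each $i$ the $\lambda_{ij}$ are then distinct. Let $\xi$ have coordinates $\lambda_{ij}$ with multiplicities $\mu_{ij}$. Apply (4.2) to test polynomials $G_i$ with
$$G_i(\lambda_{ij})=G_i'(\lambda_{ij})=0,\qquad G_i''(\lambda_{ij})=1.$$
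The corresponding function on $\mathfrak t$ has a Morse point at $\xi$. The stabiliser $S_\mu$ acts on the vanishing cycle by the determinant, which is the sign character. So the right side of (4.2) is the left side of (4.3).

The sheaf on the left of (4.2) is supported on semisimple modules satisfying (3.1) for $G$. On a simple summand, $t$ is a scalar of the form $G_i'(\lambda_{ij})$, so $t=0$. Hence each $X_i$ is diagonalisable.

Let $E$ be any module of dimension $k'$ on which the $X_i$ are diagonalisable with eigenvalues $\lambda_{ij}$ and multiplicities $\mu'$. Taking traces gives $\lambda(\mu')=0$, so $\mu'\in\mathbb Q\mu$. We make the usual rigidity count. Consider
$$D:\mathfrak{gl}_{k'}^2\to\bigoplus_i\mathfrak{gl}_{m_ik'}/[\mathfrak{gl}_{m_ik'},X_i],\qquad(\dot x,\dot y)\mapsto(\dot X_i).$$
The target has dimension $\sum\mu_{ij}'^2$. By Lemma 3.1, the cokernel is dual to $\operatorname{End}E$. The kernel contains the tangent space $T$ to the orbit of $E$. Hence
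$$0\le\dim(\ker D/T)=2\dim\operatorname{End}E-(\mu',\mu').\tag{4.4}$$
If $E$ is simple, it follows that $\mu'$ is a root and that $\ker D=T$. There is at most one such simple module. The sum of two non-isomorphic ones would have $(\mu',\mu')=8$ and $\dim\operatorname{End}=2$, contradicting (4.4).

This simple module $E$ has no self-extensions as a Jacobi module. In a first-order deformation, $t=\varepsilon\tau$ with $\tau$ a scalar. Then $G_i'(X_i-\varepsilon\tau)=0$, so $X_i-\varepsilon\tau$ is conjugate to the undeformed $X_i$. Taking traces gives $3k'\tau=0$. So the deformation lies in $\ker D=T$.

Thus the local potential at $E$ given by Lemma 2.3 has Jacobi algebra $\mathbb C$. By Lemma 2.1, the BPS stalk is $\mathbb Q$ at $E$, and zero at $E^{\oplus m}$ for $m>1$. Finally, if $\mu$ is a root, then a simple $E$ with $\mu'=\mu$ exists, by (S) and Lemma 3.2. This proves (4.3).

**Step 4. Conclusion.**

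Irreducible representations of $S$ are indexed by tuples of partitions $\kappa=(\kappa^i)$. Write $\mathbb H_\kappa$ and $V_\kappa$ for the multiplicity spaces in $\mathbb H$ and $V(h)$. By (4.1),
$$B_k(W_F)=\bigoplus_\kappa\mathbb H_\kappa\otimes V_\kappa.$$
We use Young's rule. The representation $\kappa$ has $S_\mu$-invariants exactly when $\kappa$ dominates $\mu$. It contains the sign character of $S_\mu$ exactly when the transpose $\kappa^T$ dominates $\mu$. In both cases equality gives multiplicity one.

Call $\kappa$ *narrow* if all parts of $\kappa^i$ are at most $p_i$, for every $i$. If $\kappa$ is not narrow, it has invariants under some subgroup $S_{p_i+1}$. On $\mathfrak t/S_{p_i+1}$, the power sum of degree $p_i+1$ in the permuted variables is a coordinate, and it occurs linearly in $h$. So $h$ is a submersion at the origin of this quotient. Hence $V(h)^{S_{p_i+1}}=0$ and $V_\kappa=0$.

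If $\kappa$ is narrow, then $\kappa^T$ is a nonnegative vector in $L$. By (4.3), $\mathbb H_\kappa\neq0$ forces $\kappa^T$ to be a root. This means that $k\le\ell$ and that $\kappa^T$ is balanced, so $\kappa=\nu$. In particular $B_k(W_F)=0$ for $k>\ell$.

Let $k\le\ell$. Every $\kappa$ whose transpose dominates $\nu^T$ is narrow, so (4.3) with $\mu=\nu^T$ gives $\mathbb H_\nu=\mathbb Q$. The only narrow $\kappa$ dominating $\nu$ is $\nu$ itself. Therefore
$$B_k(W_F)=V_\nu=V(h)^{S_\nu}=V(h_\nu).\qquad∎$$

**Proposition 4.2.** *For any $F$ and $k\le\ell$, the formal germ $h_\nu$ is equivalent, up to adding squares, to $g(\lfloor\ell/k\rfloor,n_k(F))$. The numbers $n_k(F)$ are as in the table of Theorem B.*

*Proof.* A point of $\mathfrak t/S_\nu$ is a tuple of monic polynomials $D$, one for each part of $\nu$, whose roots have total sum $\tau=0$. Introduce a Lagrange multiplier $t$. The derivative of $\sum_{D(z)=0}(F_i(z)-tz)$ in the direction $\dot D$ is
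$$-\operatorname{Res}\,(F_i'-t)\dot D\,dz/D.$$
The residue pairing is perfect. So the critical scheme is defined by $\tau=0$ and the conditions $D\mid P_i$.

Hence the Milnor algebra is $\mathcal O/(\tau)$, where $\mathcal O=\bigotimes_{\mathbb C[[t]]}\mathcal O_i$ and $\mathcal O_i$ classifies factorisations of $P_i$ into degrees $r_i$ and $p_i-r_i$. The algebra $\mathcal O$ is free over $\mathbb C[[t]]$. Its geometric generic points correspond to the balanced vectors $\alpha$ of degree $k$, and at these $\tau=\lambda(\alpha)$. Taking the norm of $\tau$ shows that the Milnor number is $n_k(F)$.

Put $d_i=\min(r_i,p_i-r_i)\le2$, and let $u_i$ be the sum of the roots of the factor of degree $d_i$. Then $\tau\equiv\sum\pm u_i$ modulo $t$.

*Milnor numbers.* The roots of $P_i$ have valuation $1/p_i$, and their leading coefficients differ by the $p_i$th roots of unity. So $u_i$ has valuation $1/p_i$ whenever $d_i>0$, with one exception. For $(p_i,d_i)=(4,2)$, two of the six factorisations give valuation at least $1/2$.

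For $\ell\ge4$ the $p_i$ are distinct, and the leading terms of $\sum\pm u_i$ do not cancel. Summing valuations gives
$$(6,5,2,1),\qquad(8,6,4,2,1),\qquad(6,6,4,3,2,1).$$
For $\ell=3$, the leading terms of $\lambda_{2j}+\lambda_{3j'}$ cancel for either none or three of the nine pairs. When they cancel, the valuation is at least $2/3$. This gives $(6,3,1)$, or $(7,n_2,1)$ with $n_2\geq4$. These values agree with [BW, KP].

*Types.* If $d_i=1$, then $\mathcal O_i=\mathbb C[[u_i]]$ with $t=F_i'(u_i)$. If $d_i=2$, then $\mathcal O_i$ is generated by $u_i=a+b$ and $v=ab$, with relations
$$\frac{F_i'(a)-F_i'(b)}{a-b}=0,\qquad 2t=F_i'(a)+F_i'(b).$$
Modulo terms of degree three in $u_i,v$, these relations read
$$u_iv=cv^2,\ \ t=c'v^2\ \ (c'\ne0)\quad\text{for }p_i=4,\qquad v^2=0,\ \ t=0\quad\text{for }p_i=5.$$

If $k>\ell/2$, then $\sum d_i\le2$ in every case. The Milnor algebra then has embedding dimension at most one, so the type is A.

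In the other cases $\sum d_i=3$, and the embedding dimension is two. The quadratic initial forms of the relations are as follows, modulo the linear relation $\sum\pm u_i=0$.

| $(\ell,k)$ | $(d_i)$ | quadrics |
|---|---|---|
| $(2,1)$ | $(1,1,1)$ | $c_1u_1^2-c_2u_2^2,\ c_1u_1^2-c_3u_3^2$, all $c_i\ne0$ |
| $(4,2)$ | $(0,1,2)$ | $v^2,\ u_3v$ |
| $(5,2)$ | $(1,2)$ | $v^2,\ u_2v$ |
| $(6,3)$ | $(1,0,2)$ | $v^2,\ u_1^2$ |
| $(3,1),(4,1),(6,1)$ | $(1,1,1)$ | $u_1^2$ |
| $(5,1)$ | $(2,1)$ | $v^2$ |
| $(6,2)$ | $(0,1,2)$ | $v^2$ |

These quadrics span the partial derivatives of the cubic part of the corank two singularity. In the first four rows the cubic is nonzero and not a cube, so the type is $D_n$ with $4\le n\le\infty$. In the last three rows it is a nonzero cube and the Milnor number is at most $8$, so the type is E. ∎

## 5. From NCCRs to model potentials

Let $O=\mathbb C[[s]]$, with $t=s^N$ and $N$ sufficiently divisible. Let $\zeta$ be a primitive $N$th root of unity. Consider a finite or affine diagram, a subdiagram $J$ of finite type, and a linear map $\lambda$ from the root lattice to $sO$ that kills the imaginary roots. Call $\lambda$ *admissible* if:

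* (a) $\lambda(\zeta s)=\lambda(s)\circ\gamma$ for some $\gamma$ in the Weyl group $\mathcal W_J$;
* (b) for each component $K$ of $J$, the deformation over $\mathbb C[[t]]$ of the Du Val singularity of type $K$ classified by $\lambda|_K$ has regular total space.

We use the following known results. Affine preprojective algebras are understood to be completed.

**(G1)** [Pi, KM, Re] For a finite diagram with Cartan space $\mathfrak h$, the partial resolution contracting $J$ has semi-universal deformation over $\mathfrak h/\mathcal W_J$. Its pullback to $\mathfrak h$ is a contraction of the simultaneous resolution. Its singular points deform by restriction to the components of $J$. Consequently, crepant resolutions with a Du Val section of this type are exactly the pullbacks along admissible $\lambda$.

**(G2)** [CBH, Kar] The simultaneous resolution carries a tilting bundle lifting the McKay bundles. Its endomorphism algebra is the affine deformed preprojective algebra, which is flat over $\mathfrak h$.

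**(G3)** ([vG, §3], building on [IW2]) The chambers of the arrangement $\{\delta^\perp\}_{\delta\in\mathrm{RR}}$ correspond to two-term tilting complexes $T$. There are no nonzero semistable modules for $\theta$ in a chamber. For chambers in $\{\theta(r)>0\}$:

* $\Lambda'=\operatorname{End}T$ is an NCCR of some type $J'$.
* $T/tT\cong e_{J'}I_we_J$, with endomorphism ring $e_{J'}\Pi e_{J'}=\Lambda'/t$. Here $I_w$ is the tilting ideal of a Weyl group element $w$ with $w\mathbb ZJ'=\mathbb ZJ$.
* The equivalence from $\Lambda'$ to $\Lambda$ acts on dimension vectors through $w$.
* For $\theta$ generic in a wall, one of the two adjacent $T$ identifies the $\theta$-semistable modules with the finite-dimensional modules over $\Lambda'/(1-e_*)$, for some vertex $*$.

**(G4)** [VdB, §6] For generic $\theta\in r^\perp$, the main component of the moduli space of $\theta$-stable $\Lambda$-modules of dimension $r$ is a crepant resolution. The universal module gives a derived equivalence. This is stated in [VdB] for rings of finite type; the proof is the same over a complete local base.

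**Proposition 5.1.** *There is an admissible $\lambda$ with $\Lambda\otimes O\cong e_J\Pi^\lambda e_J$. For $\Lambda'$ as in (G3), one may take $\lambda\circ w$.*

*Proof.* First let $\Lambda=\Lambda_Y$ be standard, and take $\lambda$ from (G1). Pull the tilting bundle of $Y$ back to the simultaneous resolution over $O$. On the central fibre it is the sum of the McKay bundles indexed by $\hat\Delta\setminus J$ [vG, §2]. Rigid bundles lift uniquely, so (G2) gives the isomorphism.

Next we lift the tilting ideals. At a vertex $v$, the signed arrows give maps of projective $\Pi^\lambda$-modules
$$P_v\xrightarrow{\ b\ }\bigoplus_uP_u\xrightarrow{\ a\ }P_v,\qquad ab=\lambda(\alpha_v),$$
where the sum runs over the edges at $v$. Modulo $s$, the map $b$ is injective with cokernel $e_vI_v$. So $\operatorname{coker}b$ is $O$-flat. Let $a'$ be the projection to $\operatorname{coker}b$. The map $ba-\lambda(\alpha_v)$ kills the image of $b$, so it factors as $b'a'$. Then $a'b'=-\lambda(\alpha_v)$.

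As for the reflection functors of [CBH], the maps $a',b'$ and the remaining arrows satisfy the relations of $\Pi^{\lambda\circ\sigma_v}$. Hence $\operatorname{coker}b\oplus\bigoplus_{u\ne v}P_u$ is an $O$-flat bimodule lifting $I_v$. Now $I_w$ is the derived tensor product of the $I_v$ along a reduced word [BIRS]. So it lifts to an $O$-flat $(\Pi^{\lambda\circ w},\Pi^\lambda)$-bimodule $\tilde I_w$.

Suppose the first assertion holds for $\Lambda$. Both $T\otimes O$ and $e_{J'}\tilde I_we_J$ are flat lifts of the rigid module $T/tT$, so they are isomorphic. The resulting map
$$e_{J'}\Pi^{\lambda\circ w}e_{J'}\to\Lambda'\otimes O$$
is an isomorphism modulo $s$, hence an isomorphism. Admissibility is preserved because $w$ identifies the root systems of $J'$ and $J$.

Finally, $R$ has a crepant resolution $Y$ by [VdB]. Any NCCR is the endomorphism ring of a tilting $\Lambda_Y$-module of projective dimension at most one [IW1], so the previous paragraph applies to it. The resulting type agrees with any given type up to a diagram automorphism. Indeed, two presentations of $\Lambda/t$ as an endomorphism ring of a reflexive module differ by an automorphism of $R/t$ and a rank one twist. Both operations preserve the McKay graph. ∎

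**Lemma 5.2.** *Two module-finite $\mathbb C[[t]]$-algebras $A,A'$ that become isomorphic over $O$ are isomorphic.*

*Proof.* We get two semilinear actions of $\mathbb Z/N$ on $A\otimes O$, with invariants $A$ and $A'$. Both actions are trivial modulo $s$. They differ by a cocycle with values in the group of $O$-algebra automorphisms that are trivial modulo $s$. This group has a complete filtration whose quotients are $\mathbb Q$-vector spaces. So the cocycle is a coboundary. ∎

**Proposition 5.3.** *Let $\delta_0\in\mathbb NQ_0$ be indivisible, with some multiple a real restricted root. Take generic $\theta\in\delta_0^\perp$ with $\theta(r)>0$. Then the $\theta$-semistable modules are equivalent to the finite-dimensional modules over the contraction algebra of an irreducible crepant resolution, possibly of another cDV singularity. The simple module corresponds to dimension vector $\delta_0$.*

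*If this resolution has invariants $\ell$ and $n_k$, then for $k\geq1$ we have $k\delta_0\in\mathrm{RR}$ exactly when $k\le\ell$. In that case $n(k\delta_0)=n_k$.*

*Proof.* Take $\Lambda'$, $w$ and $*$ from (G3), and put $A=\Lambda'/(1-e_*)$. Let $\Gamma$ be the component of $J'\cup\{*\}$ containing $*$. It is a proper subdiagram of $\hat\Delta$, so it has finite type. By Proposition 5.1,
$$A\otimes O\cong e_*\Pi^{\lambda\circ w}(\Gamma)e_*.$$
The restriction of $\lambda\circ w$ to $\Gamma$ is admissible for $\Gamma\setminus\{*\}$. By (G1) it defines an irreducible crepant resolution. Its contraction algebra has the same base change to $O$ as $A$, so it is isomorphic to $A$ by Lemma 5.2.

Finally, $w$ takes the roots of $\Gamma$ with coefficient $k$ at $*$ bijectively to the roots restricting to $k\delta_0$. ∎

**Lemma 5.4.** *For an irreducible crepant resolution, $n_1=\dim A^{\rm ab}$. The numbers $\ell$ and $n_k$ do not depend on the choice of $t$.*

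*Proof.* For a flop with convergent $\lambda$, the first claim follows from the deformation argument of [BKL, Ka], which does not need $t$ to be generic. We recall it. The Hilbert scheme at $C$ is $\operatorname{Spec}A^{\rm ab}$, and its length is conserved when the threefold is deformed. Move the classifying arc so that it meets the discriminant transversally. The curves of class $[C]$ become $(-1,-1)$-curves. There is one for each zero of $\prod\lambda(\alpha)$, where the product runs over roots with coefficient one at $*$.

In general, approximate $\lambda$ in the $s$-adic topology by admissible polynomial maps that kill no root. This is possible because (a) only requires the coefficient of $s^m$ to lie in the $\zeta^m$-eigenspace of $\gamma$, and (b) depends only on a finite jet. Both sides of $n_1=\dim A^{\rm ab}$ are continuous in $\lambda$, with values in $\mathbb N\cup\{\infty\}$. For the right side, this holds because $A^{\rm ab}\otimes O$ is pulled back along $\lambda$ from a fixed finite $\mathbb C[\mathfrak h]$-module. This proves the first claim.

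The length is the rank of the nontrivial summand of the tilting bundle, so it is independent of $t$. For $k\le\ell$, the class $\delta_0=k[C]+r$ is indivisible, and $n_k=n(\delta_0)$ because $\lambda$ kills the imaginary root. By Proposition 5.3 and the first claim, $n(\delta_0)$ is the dimension of the abelianised deformation algebra of the stable $\Lambda_Y$-module of class $\delta_0$. That algebra does not depend on $t$. ∎

**Proposition 5.5.** *Let $A$ be the contraction algebra of an irreducible crepant resolution. If $\ell=1$, then $A\cong\mathbb C[[t]]/(t^{n_1})$, where $t^\infty=0$. If $\ell\ge2$, then $A\cong\operatorname{Jac}(W_F)$ for a model potential of length $\ell$ with $n_k(F)=n_k$.*

*Proof.* We first find a Du Val section of type $\Gamma_\ell$, where $\Gamma_1=A_1$. For flops this is the theorem of Katz and Morrison [KM]. In general, approximate $\lambda$ as in Lemma 5.4. This gives a flop of the same length, whose hypersurface equation agrees with that of $R$ to arbitrarily high order. The singularity $\Gamma_\ell$ is finitely determined. So a section of that type for the flop gives one for $R$.

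By Lemma 5.4 we may take this section as $t$. The case $\ell=1$ now follows from Proposition 5.1 and Lemma 5.2.

For $\ell\geq2$, write $\lambda(\mu)=\sum\lambda_{ij}\mu_{ij}$, normalised uniquely by $\sum_j\lambda_{ij}=0$ for $i\ge2$. By (a), the polynomial $P_i=\prod_j(z-\lambda_{ij})$ has coefficients in $\mathbb C[[t]]$. By (b), the threefold $uv=P_i(z)$ is regular, so $P_i(0)$ has order one in $t$. Hence $P_i$ is a unit times $F_i'(z)-t$, for some $F_i$ of order $p_i+1$. Now apply (3.2), Proposition 5.1 and Lemma 5.2. ∎

## 6. Proof of Theorem B

If $\ell=1$, then up to squares $W\sim x^{n_1+1}$, read as $0$ when $n_1=\infty$. The one-loop quiver has simple representations only in dimension one, and the result follows. So assume $\ell\ge2$, and take $F$ from Proposition 5.5.

**The case $\dim A<\infty$.** Truncating the $F_i$ at high order changes neither the Jacobian ideal nor the $n_k$. So we may take them to be polynomials.

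Add squares to $W_F$ so that it has as many variables as $W$. The isomorphism of Jacobi algebras lifts to an automorphism of the completed free algebra. Truncating this automorphism at high order gives a polynomial potential with the same Jacobian ideal as $W$, and right equivalent to $W_F$ plus squares. The result follows from Lemmas 2.1 and 2.4 and Propositions 4.1 and 4.2.

**The case $\dim A=\infty$.** By Proposition 4.2, either $\ell=2$, or $\ell=3$ with invariants $(7,\infty,1)$. For $\ell=2$ we also have $n_2=\infty$. Indeed, if $\lambda$ kills a root of degree one, it kills its Galois conjugate, and their sum is the root of degree two.

Replace $W$ by its reduced part. It suffices to show that $W$ is right equivalent to a polynomial model potential of length $\ell$ with the same $n_k$. The normal forms below occur in [BW] up to isomorphism of algebras; we need them up to right equivalence.

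The commutative germs $W^{\rm ab}$ and $W_F^{\rm ab}$ both have Milnor algebra $A^{\rm ab}$. The second is $h_\nu$ for $k=1$. The proof of Proposition 4.2 reads the type off the Milnor algebra, so $W^{\rm ab}$ has type D for $\ell=2$ and type $E_7$ for $\ell=3$.

*Length two.* We may take the cubic part to be $xy^2+cx^3$. In its Jacobi algebra $xy=-yx$, and $HH_0$ is spanned by $y$ and the powers of $x$. So Lemma 2.2 gives $W\sim xy^2+f(x)$, with relations $xy=-yx$ and $y^2=-f'(x)$.

Since $y$ commutes with $f'(x)$, it annihilates the odd part of $f'$. If that part were nonzero, the algebra would be finite-dimensional. So $f$ is odd.

If $f\ne0$ has order $m$, rescale and apply Lemma 2.2 with $W_0=xy^2+x^m$. For odd $j>m$, the element $x^j$ is a multiple of $x^{j-m+1}y^2$. This is zero in $HH_0$, being cyclically equal to its own negative. Hence $W\sim xy^2+x^m$ plus an even series, and the even series vanishes as before.

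So we may take $f$ to be a polynomial. Up to cyclic equivalence,
$$xy^2+f(x)=\frac{(ax+y)^3+(ax-y)^3}{6a}+\Big(f(x)-\frac{a^2x^3}{3}\Big).$$
For general $a$ this is a model potential of length two, in the variables $ax+y$ and $ax-y$. It has $n_1=\dim A^{\rm ab}$ and $n_2=\infty$, as required.

*Length three.* Arrange that $W^{\rm ab}=x^3+xy^3$, and give $x,y$ weights $3,2$. Cyclic words of weight at most $9$ are determined by their abelianisations. So the lowest weight part of $W$ is $W_0=x^3+xy^3$. Its relations are
$$3x^2+y^3=0,\qquad \rho:=y^2x+yxy+xy^2=0.$$
Work modulo the central element $y^3$. The cyclic words are then $1,x,y,y^2$ and the words in $a=xy$ and $b=xy^2$. We have
$$x\rho=a^2+bx,\qquad x\rho y=ab+ba,\qquad x\rho y^2=b^2.$$
The term $bx$ vanishes inside any cyclic word in $a,b$. So these relations kill all such words of length at least two.

Hence $HH_0(\operatorname{Jac}W_0)$ is spanned by the $y^j$ and $xy^j$. The relation $\rho y^{j-2}$ kills $xy^j$ for $j\ge2$. By Lemma 2.2,
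$$W\sim x^3+xy^3+f(y),\qquad\operatorname{ord}f\ge5.$$

By (S) and (3.2), $A$ has a continuous two-dimensional simple representation over $\overline{\mathbb C((t))}$. In it $x^2$ and $y^3$ are scalars while $x$ and $y$ are not, so $\operatorname{tr}x=0$. If $y$ were nilpotent, the relation $\rho+f'(y)=0$ would give $yxy=0$, contradicting simplicity. So $y=\operatorname{diag}(c,\omega c)$, where $c\ne0$ has positive valuation and $\omega$ is a primitive cube root of unity.

Multiply $\rho+f'(y)=0$ by $y^{-2}$ and take the trace. With $e(y)=f'(y)/y^2$, this gives $e(c)+e(\omega c)=0$. Since $1+\omega^j\neq0$ for every $j$, we get $f=0$. Thus $W\sim x^3+xy^3$.

The same argument applies to the polynomial model potential $x^3+y^4-(x+y)^4$, whose invariants are $(7,\infty,1)$. So $W$ is right equivalent to it. ∎

## 7. Proofs of Theorem A and Corollary C

**Theorem A, parts (1) and (2).** The vector $r$ is indivisible: it has a coefficient $1$ for a standard NCCR, and (G3) transports it to any other. Let $\delta=k\delta_0$ with $\delta_0\ne r$ indivisible. Choose a generic rational $\theta\in\delta_0^\perp$ with $\theta(r)>0$.

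If no multiple of $\delta_0$ is a restricted root, then $\theta$ lies in a chamber. So $B(\delta)=0$ by (G3) and (II). This is van Garderen's argument.

Otherwise Proposition 5.3 applies. There is a unique stable module $M$, and the semistable locus in dimension $\delta$ is the single point $M^{\oplus k}$. By (II) and Lemma 2.3, $B(\delta)=B_k(W')$ for a polynomial potential $W'$.

The algebra $\operatorname{Jac}(W')$ and the contraction algebra of Proposition 5.3 are complete local algebras with residue field $\mathbb C$. They have equivalent categories of finite-dimensional modules, so they are isomorphic. Now apply Theorem B, noting that $\ell(k\delta_0)=\lfloor\ell/k\rfloor$.

**Theorem A, part (3).** Let $\delta=mr$ and take $\theta$ as in (G4). The closed fibre $C$ of that resolution is a tree of $|Q_0|-1$ rational curves. Its points give stable modules $M_p$.

There are no other stable modules, by the argument of [BKR]. Another one would correspond to a complex $E$ supported on $C$. By stability and Serre duality, $\operatorname{Hom}^i(E,\mathcal O_p)=0$ for $i\ne1,2$ and all $p$. A nonzero complex of homological dimension at most one cannot have support of codimension at least two.

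So the polystable modules are sums of the $M_p$. The local Jacobi algebra of Lemma 2.3 is a product of copies of $\mathbb C[[x,y,z]]$. If two distinct points occur, the reduced quiver is disconnected, and the BPS stalk is zero.

At $M_p^{\oplus m}$, the Jacobian ideal of the reduced potential is the commutator ideal. So the potential has zero abelianisation, and its cubic part is a nonzero multiple of $x[y,z]$. By Lemma 2.2 it is right equivalent to $x[y,z]$ plus a series in the monomials $x^ay^bz^c$. This series vanishes, because the abelianisation is zero.

For $x[y,z]$, the BPS sheaf is the constant sheaf $\mathbb L^{-3/2}$ on the small diagonal [D3, §5]. So on the locus of semistable $\Lambda$-modules, $\mathcal{BPS}^\theta$ is a local system on the diagonal copy of $C$, with stalk $\mathbb L^{-3/2}$. Since $C$ is simply connected, (II) gives $B(mr)=H^*(C)\otimes\mathbb L^{-3/2}$. ∎

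**Corollary C.** For an isolated ADE singularity with Milnor number $n$, the structure $V(g)$ lies in degree zero and has dimension $n$. It is pure of weight zero, because its monodromy has finite order. Together with the values of $V(A_\infty)$ and $V(D_\infty)$ and Theorem A(3), this gives (1), (2) and purity.

Negating roots, or translating them by imaginary roots, changes $\lambda(\alpha)$ at most by a sign. So membership of $\mathrm{RR}$ and the numbers $\ell(\delta)$, $n(\delta)$ depend only on $\pm\delta$ modulo $r$. By Proposition 5.1 they are also preserved under the identification of dimension vectors given by a mutation. This proves (3).

For (4), consider semistable sheaves of class $k[C]$ and Euler characteristic $\chi$ on a flop. After twisting by a line bundle we may assume $\chi\geq0$. Van den Bergh's heart is a tilt of coherent sheaves by slope. So the semistable sheaves of this slope correspond to the semistable $\Lambda_Y$-modules on the wall of $\delta=k[C]+\chi r$. Write $\delta=m\delta_0$ with $\delta_0$ indivisible.

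Their BPS cohomology is $B_m(W)$, where $W$ is the convergent Ext-quiver potential of the unique stable sheaf [T2, D1]. Its Jacobi algebra is the algebra of Proposition 5.3. This is finite-dimensional, because for a flop $\lambda$ kills no real root. Neither that proposition nor Theorem B needs a polynomial presentation of $\Lambda_Y$.

So the BPS cohomology is zero for $k>\ell$, and is $V\big(g(\lfloor\ell/k\rfloor,n_k)\big)$ for $k\le\ell$. It is pure and independent of $\chi$. ∎
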